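\documentclass[11pt]{article}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{times}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb, mathtools}
\usepackage[colorlinks, citecolor=blue, linkcolor=blue, urlcolor=blue]{hyperref}
\usepackage{microtype}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\renewcommand{\Pr}{\operatorname{\mathbf{Pr}}}
\newcommand{\E}{\operatorname{\mathbf{E}}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tcO}{\widetilde{\mathcal{O}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ee}{\mathbf{e}}
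\newcommand{\one}{\mathbf{1}}
\newcommand{\rnd}[1]{\lfloor #1\rceil}

\title{Deterministic Approximation for Counting Knapsack\\ in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \#Knapsack problem, the input is a list of $n$ integer weights and a capacity $T$, and the
output is the number of subsets that fit within the capacity. A randomized
$(1\pm\eps)$-approximation can be computed in $\cO(n+\eps^{-1-\delta})$ time for every fixed
$\delta>0$ [Chen, Ma, Mao, and Zhang, 2026]. The fastest known deterministic algorithm takes
$\tcO(n^{2.4}/\eps^{1.4})$ time [Jin, Park, and Saha, 2026].

We give a deterministic algorithm that takes $\tcO(n+\eps^{-2})$ time for weights of any size. The
dependence on $n$ is optimal up to logarithmic factors. We also obtain the deterministic bound
$\tcO(n+\eps^{-1-\delta}\polylog T)$, which matches the randomized one up to logarithmic factors
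whenever the weights have $(n/\eps)^{o(1)}$ bits. The main ingredients are a deterministic
near-linear-time inverse Littlewood--Offord theorem and a deterministic way to choose a small set of
frequencies for Fourier inversion.
\end{abstract}

\section{Introduction}
\label{sec:intro}
For nonnegative integers $w_1,\dots,w_n$ and $T$, the \#Knapsack problem asks for
\[
    Z\coloneqq\Bigl|\Bigl\{I\subseteq\{1,\dots,n\}:\sum_{i\in I}w_i\le T\Bigr\}\Bigr|.
\]
Computing $Z$ exactly is \#P-hard. It can be approximated within a factor $1\pm\eps$ in
$\poly(n/\eps)$ time, both by randomized algorithms (FPRASes) and by deterministic ones (FPTASes).
This makes it a natural problem on which to measure how much time randomness saves in approximate
counting.

The first \emph{randomized} algorithms were based on Markov chains. Dyer et al.~\cite{DFKKPV93}
obtained subexponential time, and Morris and Sinclair~\cite{MS04} obtained polynomial time.
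Dyer~\cite{Dyer03} combined rounding, dynamic programming and sampling to reach
$\tcO(n^{2.5}+n^2/\eps^2)$,\footnote{The notation $\tcO$ suppresses powers of $\log(n/\eps)$. It
never suppresses a dependence on $T$.} which Feng and Jin~\cite{FJ25} improved to
$\tcO(n^{1.5}/\eps^2)$. Jin, Park, and Saha then reached $\tcO(n/\eps^2)$ by exponential tilting
(see the account in~\cite{CMMZ26}). Most recently, Chen, Ma, Mao, and Zhang~\cite{CMMZ26} obtained
$\cO(n+\eps^{-1-\delta})$ time for every fixed $\delta>0$.

Progress on \emph{deterministic} algorithms has been slower. The FPTASes of Gopalan et al.\ and
\v{S}tefankovi\v{c} et al.~\cite{GKMSVV11,SVV12} led to the bound $\tcO(n^3/\eps)$, with later
refinements in~\cite{RT14,Halman16}. Gawrychowski, Markin, and Weimann~\cite{GMW18} obtained
$\tcO(n^{2.5}/\eps^{1.5})$ by convolving sparsified count functions. Jin, Park, and
Saha~\cite{JPS26} added a deterministic balancing argument and obtained $\tcO(n^{2.4}/\eps^{1.4})$,
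the best bound known before this work. They asked whether quadratic or subquadratic time is
possible, or whether some barrier prevents it. The strongest form of this question is the following.
\begin{center}
    {\bf Question:} {\it Can \#Knapsack be approximated deterministically in time near-linear in
    $n$?}
\end{center}

\paragraph*{Our Results.}
We show that it can. Moreover, the dependence on $\eps$ can be made additive.

\begin{theorem}
\label{thm:main}
For every fixed $\delta>0$, \#Knapsack has a deterministic $(1\pm\eps)$-approximation algorithm with
running time
\[
    \tcO\bigl(n+\eps^{-1-\delta}+\eps^{-1}\min\{n,\eps^{-1}\}\bigr).
\]
In particular, it has an FPTAS with running time $\tcO(n+\eps^{-2})$.
\end{theorem}

This bound is at most $\tcO(n/\eps^{1+\delta})$, so it improves both exponents of~\cite{JPS26}. Its
last term comes only from convolving pairs of explicit lists. That step can be made faster if a
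polylogarithmic dependence on $T$ is allowed.

\begin{theorem}
\label{thm:logT}
For every fixed $\delta>0$ there is a constant $C$ such that \#Knapsack has a deterministic
$(1\pm\eps)$-approximation algorithm with running time
$\tcO\bigl(n+\eps^{-1-\delta}\log^C(2T)\bigr)$. There is also a constant $c>0$ such that the running
time is $\tcO(n+\eps^{-1-\delta})$ whenever $\log T\le(n/\eps)^c$.
\end{theorem}

Together, the two theorems match the randomized bound of~\cite{CMMZ26} up to logarithmic factors in
all but one regime. The exception is when the weights have more than $(n/\eps)^c$ bits and, at the
same time, $\sqrt n<1/\eps<n^{1/\delta}$. We do not match it there.

\subsection{Technical Overview}

\paragraph*{The randomized framework.}
Our algorithm has the same outline as that of Chen, Ma, Mao, and Zhang~\cite{CMMZ26}. Exponential
tilting turns $Z$ into an expectation of size $\Omega(1/n)$ under a product distribution. After a
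rounding step, the items split into a \emph{core} and an \emph{exceptional set}. The core weights are
integer combinations of a few generators, so they can be shortened by the method of Frank and
Tardos~\cite{FT87}. The core is counted by Fourier inversion, and the few exceptional items in a
typical solution are added by inclusion--exclusion.

Several of our tools also appear in~\cite{CMMZ26}: periodized dyadic windows, an entire-function
expansion of the characteristic function, a second tilt analyzed by a local limit theorem, and the
signed generating function for the exceptional items. We prove the versions that we need. Their
algorithm uses randomness to find the tilt, to find the core, to choose the period, and to estimate
the contribution of the exceptional items. The first use is easy to remove. Our contribution is to
remove the other three.

\paragraph*{Finding the core.}
Call a list of weights $\eta$-separated if its subset sums differ pairwise by at least $\eta$. We
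keep the items in a binary tree. Each node holds a short separated list that approximately generates
the lists of its children. We repeatedly peel off the best separated list in the tree, until the
peeled lists form a fractional packing of value one. The packing certifies that the random sum is
anti-concentrated at some scale $\eta$, so rounding at this scale is harmless. The tree certifies
that the surviving items have logarithmic rank after this rounding. This is an algorithmic statement
in the spirit of the inverse Littlewood--Offord theorems~\cite{TV09,NV11}.

\paragraph*{Choosing the frequencies.}
Replacing a Fourier integral by a sum with period $M$ causes an aliasing error. For a Gaussian window
this error is nonnegative, so the period with the smaller computed sum is the one with the smaller
error. We can therefore build $M$ one small prime at a time, as in the deterministic hashing of Chan
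and Lewenstein~\cite{CL15}.

The resulting period can be as large as $\sqrt n/\eps$. To avoid the factor $\sqrt n$, we find one
\emph{anchor} item whose phase is close to zero at every frequency that matters. Items of this kind
correspond to generators of low importance in Cayley graph sparsification~\cite{BKLM25}. We find one
by running Blum--Kalai--Wasserman elimination~\cite{BKW03} inside a tournament. The anchor confines
the relevant frequencies to a two-dimensional progression of size about $1/\eps$.

\paragraph*{Exceptional items.}
These reduce to polylogarithmically many convolutions of lists of length $\tcO(1/\eps)$. Brute force
gives Theorem~\ref{thm:main}. For Theorem~\ref{thm:logT}, we choose periods for many thresholds at
once. The closest earlier result is the deterministic algorithm of Fischer, Jin, and Xu~\cite{FJX24},
which approximates the individual entries of a convolution. We need its prefix sums.

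\subsection{Open Problems}
Can the dependence on $T$ in Theorem~\ref{thm:logT} be removed? By Section~\ref{sec:exceptional}, it
would suffice to solve the following problem deterministically in $m^{1+o(1)}$ time, for any word
length: given two distributions with $m$ atoms each, approximate the distribution function of their
convolution within $1/m$ everywhere. It also remains open whether $\tcO(n)$ can be lowered to
$\cO(n)$ deterministically, and whether one can take $\delta=0$.

\subsection{Paper Organization}
Section~\ref{sec:prelim} fixes the notation and the model. Section~\ref{sec:structure} finds the
core, Section~\ref{sec:threshold} computes threshold probabilities for it, and
Section~\ref{sec:exceptional} counts the exceptional items. Section~\ref{sec:fptas} combines these
tools and proves both theorems.

\section{Preliminaries}
\label{sec:prelim}

\paragraph{Assumptions.}
An item heavier than $T$ can be discarded, and an item of weight zero doubles the answer. So we assume
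$1\le w_i\le T$. A subset is \emph{feasible} if its weight is at most $T$, and we identify subsets
with vectors in $\{0,1\}^n$. It suffices to achieve relative error $\cO(\eps)$.

Fix a sufficiently small constant $\delta>0$. Hidden constants may depend on $\delta$, except that the
constant in an exponent $\cO(\delta)$ is absolute. Let $N=2^L=\Theta(n/\eps)$ be a power of two that
exceeds both $n/\eps$ and a large constant depending on $\delta$. We write $\polylog$ for
$L^{\cO(1)}$. A quantity is \emph{negligible} if it can be made smaller than $N^{-C}$ for any desired
constant $C$, and $o(1)$ refers to $N\to\infty$.

\paragraph{Computational Model.}
As in~\cite{CMMZ26}, we use a word RAM with multiplication and division on words of
$\Theta(\log T+\log N)$ bits. Weights and thresholds are exact rationals with
$\cO(\log T)+\polylog$ bits, and phases are reduced modulo $1$ exactly. Probabilities, Fourier
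coefficients and counts, including the output, are floating-point numbers with $\polylog$ bits. Each
numerical routine below amplifies rounding errors by at most $2^{\polylog}$, so these errors are
negligible and we do not track them. We do not assume unit-cost arithmetic on $n$-bit counts.

\paragraph{Product Distributions.}
Write $\ee(x)=e^{2\pi ix}$, $\rnd{x}=\lfloor x+1/2\rfloor$ and $\|x\|=|x-\rnd x|$. The Fourier
transform is $\widehat f(\xi)=\int f(x)\ee(-\xi x)\,dx$. The vector $X\in\{0,1\}^n$ has independent
coordinates with $\Pr[X_i=1]=p_i\le2/3$, and $v_i=p_i(1-p_i)$. The \emph{mass} of a set $I$ of items
is $p(I)=\sum_{i\in I}p_i$. Put
\[
    S=w\cdot X,\qquad \varphi(\theta)=\E\ee(\theta S),\qquad D(\theta)=\sum_ip_i\|\theta w_i\|^2.
\]
Since $|1-p_i+p_i\ee(x)|^2=1-4v_i\sin^2(\pi x)\le\exp(-16v_i\|x\|^2)$, we have
\begin{equation}
\label{eq:decay}
    |\varphi(\theta)|\le e^{-2D(\theta)}.
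\end{equation}

\paragraph{Structured Weights.}
We use the following notion of low rank.

\begin{definition}[Structured weights]
Weights $w_1,\dots,w_n$ are \emph{$B$-structured} if they are given in the form $w_i=c_i\cdot\beta$,
where $\beta\in\mathbb Q^d$, $d\le B$, $c_i\in\Z^d$ and $\|c_i\|_1\le2^B$.
\end{definition}

The next lemma is the compression of Frank and Tardos~\cite{FT87}, together with a map for thresholds.

\begin{lemma}[Compression]
\label{lem:compress}
Given $B$-structured weights $w$, we can compute in $n\poly(B)$ time integers $\widetilde w_i$ of
$\poly(B)$ bits such that $z\cdot w$ and $z\cdot\widetilde w$ have the same sign for every $z\in\Z^n$
with $\|z\|_1\le2^B$. Given a threshold $t$, we can then compute in $\poly(B)$ time a number
$\widetilde t\in\Z+\frac12$ of $\poly(B)$ bits such that, for all these $z$, we have $z\cdot w\le t$
if and only if $z\cdot\widetilde w<\widetilde t$.
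\end{lemma}
\begin{proof}
For $\alpha\in\mathbb Q^d$ and $0<\tau<1$, the LLL algorithm~\cite{LLL82} finds in polynomial time an
integer $1\le q\le2^{d^2}\tau^{-d}$ with $\|q\alpha_i\|\le\tau$ for all $i$. Start with
$\beta^0=\beta$. While $\beta^{j-1}\ne0$, let $\alpha=\beta^{j-1}/\|\beta^{j-1}\|_\infty$. Applying
LLL to a $\poly(B)$-bit rounding of $\alpha$ gives $q\le2^{\poly(B)}$ and $u_j\in\Z^d$ with
$\|q\alpha-u_j\|_\infty\le4^{-B-1}$. Put $\rho_j=\|\beta^{j-1}\|_\infty/q$ and
$\beta^j=\beta^{j-1}-\rho_ju_j$. Every coordinate with $\alpha_i\in\{0,\pm1\}$ is zero in $\beta^j$,
so the process ends after $k\le d$ steps.

For $c=\sum_iz_ic_i$ we have $|c\cdot\beta^j|\le\rho_j/4$. The digits $x_j=c\cdot u_j$ satisfy
$|x_j|<Q$ for a fixed integer $Q=2^{\poly(B)}$. Define the digits of $t$ by $r_0=t$,
$t_j=\rnd{r_{j-1}/\rho_j}$ and $r_j=r_{j-1}-\rho_jt_j$, so that $|r_j|\le\rho_j/2$. If $j$ is the
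first index with $x_j\ne t_j$, then
\[
    z\cdot w-t=\rho_j(x_j-t_j)+c\cdot\beta^j-r_j
\]
has the sign of $x_j-t_j$. If there is no such index, then $z\cdot w-t=-r_k$. Truncating each $t_j$ to
$[-Q,Q]$ does not affect this lexicographic comparison. After this truncation, set
\[
    \widetilde w_i=\sum_j(10Q)^{k-j}\,c_i\cdot u_j,\qquad
    \widetilde t=\sum_j(10Q)^{k-j}t_j\pm\tfrac12,
\]
with the plus sign exactly when $r_k\ge0$. These numbers reproduce the comparison. Both $z\cdot w$ and
$z\cdot\widetilde w$ have the sign of the first nonzero $x_j$, and both vanish if there is none.
\end{proof}

\section{Finding a Low-Rank Core}
\label{sec:structure}
This section shows that, apart from a set of logarithmic mass, the weights can be rounded to
structured weights at a scale where $S$ is anti-concentrated.

\begin{lemma}[Structure Lemma]
\label{lem:structure}
Let $w_i$ be positive integers and let $N^{-\cO(1)}\le p_i\le1/2$. In $\tcO(n)$ time we can compute a
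set $E$ of items, a number $\eta\ge0$, and weights $w_i'\in[w_i,w_i+\eta/n]$ for $i\notin E$, such
that
\begin{enumerate}
    \item $p(E)=\cO(L)$;
    \item the $w_i'$ are $\polylog$-structured and have a common denominator $N^{\cO(1)}$;
    \item $\Pr[t-\eta<S\le t]\le2N^{-3}$ for every $t$.
\end{enumerate}
\end{lemma}

\subsection{Selecting Generators}
Put $d=50L$ and $H=2^d$. A list $A$ of integers is \emph{$\eta$-separated} if $|s\cdot A|\ge\eta$ for
every nonzero vector $s$ with entries in $\{-1,0,1\}$. Let $\dist(x,A)$ be the minimum of
$|x-s\cdot A|$ over all vectors $s$ with such entries, including $s=0$.

\begin{claim}
\label{claim:babai}
Given $x$ and a list $A$ of at most $d$ weights, we can find in $\polylog$ time an integer vector $c$
with $\|c\|_\infty\le H$ and $|x-c\cdot A|\le H\dist(x,A)$.
\end{claim}
\begin{proof}
Whether a given $c$ satisfies the conclusion depends only on the signs of integer combinations of $x$
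and $A$ with coefficients $2^{\cO(d)}$. By Lemma~\ref{lem:compress}, we may therefore assume that all
the numbers are integers of $\polylog$ bits.

For each power of two $\gamma\in[1/H,2|x|]$, consider the lattice of vectors $(c,c\cdot A/\gamma)$ and
the target $(0,x/\gamma)$. Babai's algorithm~\cite{Babai86} finds in polynomial time a lattice vector
whose distance to the target is at most $2^{d/2}$ times the minimum. If $\dist(x,A)\le\gamma$, this
distance is at most $2^{d/2}\sqrt{d+1}\le H/2$. Then $\|c\|_\infty\le H$ and
$|x-c\cdot A|\le\gamma H/2$. If $\dist(x,A)=0$, the choice $\gamma=1/H$ gives $x=c\cdot A$. Otherwise
some choice satisfies $\dist(x,A)\le\gamma<2\dist(x,A)$. We return the best vector found with
$\|c\|_\infty\le H$.
\end{proof}

\begin{claim}
\label{claim:select}
Given at most $2d$ items, we can select in $\polylog$ time a list $A$ of at most $d$ of them and an
integer \emph{value} $\rho\ge0$ with the following properties.
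\begin{enumerate}
    \item Each given weight is within $\rho$ of a known combination $c\cdot A$ with
    $\|c\|_\infty\le H$.
    \item If $\rho>0$, then $|A|=d$ and $A$ is $(\rho/H)$-separated.
\end{enumerate}
\end{claim}
\begin{proof}
If there are at most $d$ items, select all of them and put $\rho=0$. Otherwise build $A$ in $d$ steps.
In step $j$, apply Claim~\ref{claim:babai} to every unselected weight and the current list. Append the
item with the largest residual $|x-c\cdot A|$, and call this residual $\rho_j$. Put
$\rho=\min_j\rho_j$. The step attaining the minimum gives the first property. For the second, let $j$
be the last nonzero position of $s$. Then $|s\cdot A|$ is at least the distance from the $j$th
selected weight to the list of its predecessors, which is at least $\rho_j/H$.
\end{proof}

\subsection{Structure Lemma}
\begin{proof}[Proof of Lemma~\ref{lem:structure}]
Place the items at the leaves of a binary tree of height at most $L$. A leaf holds its item, or the
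empty list once the item is deleted. An internal node holds the list and the value that
Claim~\ref{claim:select} returns for the union of its children's lists. Let $\rho^*$ be the largest
value in the tree, or zero if there is none. Composing the representations along a path to the root,
we can write every surviving weight as
\begin{equation}
\label{eq:root}
    w_i=c_i\cdot A_{\rm root}+r_i,\qquad \|c_i\|_1\le(dH)^L,\qquad |r_i|\le L(dH)^L\rho^*.
\end{equation}

Give item $i$ a \emph{budget} equal to the power of two in $(p_i/2,p_i]$. Repeat the following for
$j=1,2,\dots$ until $\sum_jy_j\ge1$.
\begin{enumerate}
    \item Record $\rho^*$, and stop if it is zero.
    \item Let $A_j$ be the list at a node of value $\rho^*$, and let $y_j$ be the smallest budget in
    $A_j$.
    \item Subtract $y_j$ from the budgets in $A_j$. Delete the items whose budget becomes zero, and
    recompute their ancestors.
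\end{enumerate}
Every round deletes an item, and a deletion costs $\polylog$ time. The total time is $\tcO(n)$. Since
$\sum_jy_j\le3/2$, the deleted items have mass at most $3d$.

Let $\rho_0$ be the smallest recorded value and put $\eta=\rho_0/H$. Rerun the process up to the
moment when $\rho_0$ was recorded, and let $E$ be the set of items deleted by then. If $\eta=0$, then
\eqref{eq:root} is exact and we are done. Otherwise obtain $w_i'$ by rounding $r_i$ up to a multiple
of $\eta/n$. The weights $w_i'$ are combinations of $A_{\rm root}$ and $\eta/n$ with coefficients
$2^{\polylog}$, and they have denominator $nH$. This proves the first two properties.

For the third, note that every $A_j$ is $\eta$-separated, that $\sum_{j:\,i\in A_j}y_j\le p_i$, and
that $y\coloneqq\sum_jy_j\ge1$. We use \eqref{eq:decay}, convexity, and the inequality
$e^{-2\|x\|^2}\le1-\|x\|^2\le(19+\cos2\pi x)/20$ to get
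\[
    |\varphi(\theta)|\le\exp\Bigl(-2\sum_j\frac{y_j}{y}\sum_{i\in A_j}\|\theta w_i\|^2\Bigr)
    \le\sum_j\frac{y_j}{y}\prod_{i\in A_j}\frac{19+\cos(2\pi\theta w_i)}{20}.
\]
Let $\kappa\ge0$ be the Fej\'er density, for which
$\int\kappa(\theta)\ee(\theta x)\,d\theta=\max\{0,1-|x|/\eta\}$. Expand each product into exponentials
and integrate against $\kappa$. By separation, only the constant term survives. Hence, for every $t$,
\[
    \Pr\bigl[|S-t|\le\eta/2\bigr]\le2\E\max\{0,1-|S-t|/\eta\}\le2\int\kappa|\varphi|
    \le2(19/20)^d\le2N^{-3}.\qedhere
\]
\end{proof}

\section{Threshold Probabilities}
\label{sec:threshold}
Let $W$ be the largest weight and let $\sigma^2$ be the variance of $S$. The Berry--Esseen theorem
gives the distribution function of $S$ within $\cO(W/\sigma)$. We show that a further factor $\gamma$
in accuracy costs only about $1/\gamma$ additional time.

\begin{lemma}[Threshold Lemma]
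\label{lem:threshold}
Let the weights be positive and $\polylog$-structured, let $N^{-\cO(1)}\le p_i\le2/3$, and let
$N^{-2}\le\gamma\le1$. Let $Y$ be a random variable independent of $S$, given by a list of $m$ atoms.
We can compute $\Pr[S\le Y]$ within $\gamma/(1+\sigma/W)$ in time
$\tcO(n+m+N^{\cO(\delta)}/\gamma)$.
\end{lemma}

\subsection{Choosing a Period}
\label{sec:period}
In this subsection, $U$ is any random variable with values in $\Z+\frac12$ and $|U|\le2^B$, where
$L\le B\le N$. We write $\Delta$ for any quantity bounded by $N^{\cO(\delta)}B^{\cO(1)}$.

Let $g(x)=e^{-\pi x^2}$, $\Phi(x)=\int_x^\infty g$ and $\psi(x)=\Phi(2x)-\Phi(x)$. Then $|\psi|\le g$,
$\widehat g=g$, and $\widehat\psi(\xi)=(g(\xi)-g(\xi/2))/(2\pi i\xi)$. Let $r$ range over the powers
of two from $2^{-B}$ to $2^{CB}$, for a large constant $C$. By telescoping,
\begin{equation}
\label{eq:scales}
    \Pr[U<0]=\frac12+\sum_r\E\psi(U/r)+\text{negligible}.
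\end{equation}
Fix one of these $\cO(B)$ \emph{scales} $r$. For $f\in\{g,\psi\}$ and a positive integer $M$, called
the \emph{period}, Poisson summation gives
\begin{equation}
\label{eq:poisson}
    F_f(M)\coloneqq\sum_{k\in\Z}\E f(U/r+kM)
    =\frac1M\sum_{l\in\Z}\widehat f(l/M)\,\E\ee\Bigl(\frac{lU}{Mr}\Bigr).
\end{equation}
The terms with $|l|>LM$ have a negligible sum. Define the \emph{aliasing error}
\[
    \alpha(M)\coloneqq\sum_{k\ne0}\E g(U/r+kM)=F_g(M)-\E g(U/r).
\]
We have $\alpha(1)\le2$ and $|F_\psi(M)-\E\psi(U/r)|\le\alpha(M)$.

Let $P=B^{2/\delta}$, let $\mathcal P$ be the set of primes in $[P,2P]$, and put $\tau=P^{\delta-1}$.
A nonzero integer of absolute value $2^{\cO(B)}$ has $\cO(B/\log P)$ divisors in $\mathcal P$. So it
is divisible by at most a fraction $\cO(B/P)\le\tau/8$ of the primes in $\mathcal P$.

\begin{definition}[Good primes]
A prime $q\in\mathcal P$ is \emph{good} for $M$ if it is among the $\lceil3|\mathcal P|/4\rceil$
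primes with the smallest values of $F_g(Mq)$, computed with negligible error.
\end{definition}

\begin{fact}
\label{fact:good}
If $q$ is good for $M$, then $\alpha(Mq)\le\tau\alpha(M)+\text{negligible}$.
\end{fact}
\begin{proof}
The sum $\alpha(Mq)$ consists of those terms of $\alpha(M)$ with $q\mid k$. All terms are nonnegative,
and those with $|k|>2^{2B+1}$ have a negligible sum. Hence the average of $\alpha(Mq)$ over $q$ is at
most $\tau\alpha(M)/8$ plus a negligible amount. By Markov's inequality, at least $7/8$ of the primes
satisfy the claimed bound. The values $F_g(Mq)$ and $\alpha(Mq)$ differ by a number independent of
$q$, so every good prime satisfies it.
\end{proof}

Suppose we want $\alpha(M)\le\gamma'$, where $N^{-4}\le\gamma'\le1$. Start from $M=1$ and multiply by a
good prime $J$ times, where $J$ is the least integer with $\tau^J\le\gamma'/4$. Then
$\tau^{-J}\le4P/\gamma'$, and $(2P\tau)^J\le P^{2\delta J}\le(\tau^{-J})^{4\delta}$. Therefore
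\begin{equation}
\label{eq:period}
    2^J\le(2P\tau)^J\le\Delta
    \qquad\text{and}\qquad M\le(2P)^J\le\Delta/\gamma'.
\end{equation}

\subsection{Evaluating the Characteristic Function}
We use the nonuniform fast Fourier transform; see~\cite{DR93}.

\begin{fact}
\label{fact:nufft}
Let $x_1,\dots,x_m\in(\R/\Z)^2$, and let $\mathcal K\subseteq\Z^2$ be a box centered at the origin. The
linear map $(c_i)_i\mapsto(\sum_ic_i\ee(l\cdot x_i))_{l\in\mathcal K}$ and its transpose can be applied
with $\polylog$ bits of accuracy in time $\tcO(m+|\mathcal K|)$.
\end{fact}

Indeed, round each coordinate of $x_i$ to a grid whose spacing is about the reciprocal of the
corresponding side of $\mathcal K$. Expand the remaining phase in a Taylor series. Each of the
$\polylog$ monomials then needs one ordinary FFT.

\begin{lemma}
\label{lem:char}
The values $\varphi(l_1\theta_1+l_2\theta_2)$ for all $(l_1,l_2)\in\mathcal K$ can be computed with
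negligible error in time $\tcO(n+|\mathcal K|)$.
\end{lemma}
\begin{proof}
Put $y_i=p_i(\ee(\theta w_i)-1)$. By the binomial theorem and Fact~\ref{fact:nufft}, we can compute the
power sums $\sum_iy_i^j$ for $j\le10L^2$ at all the required frequencies $\theta$. Fix one of them, and
let $Q=-\operatorname{Re}\sum_iy_i$. Since $p_i\le2/3$, we have $\sum_i|y_i|^2\le4Q/3$. Define
\[
    \Pi(z)=\prod_i(1+zy_i)e^{-zy_i},\qquad\text{so that}\qquad\varphi(\theta)=e^{\sum_iy_i}\,\Pi(1).
\]
The inequality $|(1+y)e^{-y}|\le e^{|y|^2/2}$ gives $|\Pi(z)|\le e^{2|z|^2Q/3}$. In particular
$|\varphi(\theta)|\le e^{-Q/3}$, and we output zero if $Q>L^2$. Otherwise, Cauchy's estimate on $|z|=2$
bounds the $j$th Taylor coefficient of $\Pi$ by $e^{3L^2}2^{-j}$. So truncation at degree $10L^2$
causes a negligible error. The remaining coefficients follow from the power sums in $\polylog$ time,
through the formal identity $\Pi(z)=\exp(\sum_{j\ge2}(-1)^{j-1}z^j\sum_iy_i^j/j)$.
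\end{proof}

\subsection{Finding an Anchor}
\begin{lemma}[Anchor Lemma]
\label{lem:anchor}
Given $x_1,\dots,x_m\in\R/\Z$ with $m\le N$, we can find in $\tcO(m)$ time an index $i^*$ such that
\[
    \|lx_{i^*}\|^2\le\cO\Bigl(\frac{N^\delta}{m}\Bigr)\Bigl(1+\sum_i\|lx_i\|^2\Bigr)
    \qquad\text{for all integers }|l|\le N^3.
\]
\end{lemma}
\begin{proof}
Put $a=\lceil N^{\delta/3}\rceil$ and $b=\lceil N^{\delta^2/9}\rceil$, and let $h=\cO(1)$ satisfy
$b^h\ge N^4$. Round every $x_i$ to a multiple of $b^{-h}$. This changes each $\|lx_i\|$ by at most
$1/N$, which the term $1$ absorbs. We now view $x_i$ as an $h$-digit integer in base $b$.

An \emph{elimination} on a list of such integers works on copies of them and has $h$ rounds. In round
$j$, group the copies by their $j$th most significant digit. In each group, remove the smallest copy,
call its item a \emph{pivot}, and subtract that copy from the others. After round $j$, the first $j$
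digits of every remaining copy are zero. By induction, each remaining copy differs from its original by
a signed sum of at most $2^j-1$ original pivot values, with repetitions allowed. At the end there are at
most $hb$ pivots, and every other item $i$ satisfies
\[
    \|lx_i\|^2\le4^h\sum_{\text{pivots }i'}\|lx_{i'}\|^2\qquad\text{for all }l\in\Z.
\]

Given $a$ items, repeatedly run an elimination and discard its pivots, as long as more than $hb$ items
remain. This takes $\tcO(a^2)$ time and produces at least $a/(hb)-1$ disjoint sets of pivots. Declare
any remaining item the \emph{winner}. Averaging over the sets of pivots shows that the winner's value
$\|lx_i\|^2$ is at most $\cO(b/a)$ times the sum of these values over the $a$ items.

If $m<a$, any index satisfies the lemma. Otherwise choose $t$ with $m/a^2<a^t\le m/a$, and play an
$a$-ary tournament of depth $t\le3/\delta$ on any $a^t$ items. The time is $\tcO(a^{t+1})=\tcO(m)$. For
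the overall winner, the factors multiply to $\cO(b^t/a^t)=\cO(N^{\delta/3}a^2/m)=\cO(N^\delta/m)$.
\end{proof}

\subsection{Threshold Lemma}
\begin{proof}[Proof of Lemma~\ref{lem:threshold}]
Call an item \emph{large} if $\lceil\sqrt n\rceil w_i\ge W$, and let $V$ be the mass of the large
items. Then $\sigma^2\le W^2(V+1)$, so error $\gamma/(2\sqrt{V+1})$ suffices. Apply
Lemma~\ref{lem:compress} to the weights and to the atoms of $Y$. This preserves the desired probability
and the set of large items. From now on $w$, $W$, $S$ and $Y$ refer to the compressed instance.

We apply \eqref{eq:scales} to $U=S-Y$, with $B=\polylog$. It remains to compute each $\E\psi(U/r)$
within $\gamma'=\Theta(\gamma/(B\sqrt{V+1}))$.

\emph{Coarse scales: $r>W/\lceil\sqrt n\rceil$.} By Hoeffding's inequality, $|S-\E S|\le L\sqrt n\,W$
except with negligible probability. Put $R=L\sqrt n\,W+Lr=\cO(Lnr)$. The atoms of $Y$ at distance more
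than $R$ from $\E S$ contribute negligibly, and we drop them. For the others, the period
$M=\lceil4R/r\rceil=\tcO(n)$ has negligible aliasing error. We evaluate \eqref{eq:poisson} in time
$\tcO(n+m)$ by Lemma~\ref{lem:char} and Fact~\ref{fact:nufft}.

\emph{Fine scales: $r\le W/\lceil\sqrt n\rceil$.} Now $u_i\coloneqq w_i/r\ge1$ for every large item.
Choose a set $\mathcal C$ of large items that has mass $\Omega(V/L)$ and whose probabilities lie in one
interval $[p,2p]$. Put $K=\lceil\sqrt V/N^\delta\rceil$. For $i\in\mathcal C$ define
\[
    \nu_i(M)=\bigl|\{1\le k<K: M\text{ divides }\rnd{ku_i}\}\bigr|
    =\sum_{1\le k<K}\Bigl(\Bigl\lfloor\frac{ku_i+1/2}{M}\Bigr\rfloor
    -\Bigl\lfloor\frac{ku_i-1/2}{M}\Bigr\rfloor\Bigr).
\]
The standard Euclidean recursion for sums of floors computes $\nu_i(M)$ in $\polylog$ time. Let $\nu(M)$
be the average of $\nu_i(M)$ over $\mathcal C$.

\begin{claim}
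\label{claim:evaluate}
If $LM\le N^3$, then $F_g(M)$ and $F_\psi(M)$ can be computed with negligible error in time
$\tcO\bigl(n+m+(M/K)(1+\nu(M))\bigr)$.
\end{claim}
\begin{proof}
At least half of the items in $\mathcal C$ have $\nu_i(M)\le2\nu(M)$. Apply Lemma~\ref{lem:anchor} to
their numbers $u_i/M$, and write $u=u_{i^*}$. If $|l|\le LM$ and $D(l/(Mr))\le L^2$, then
\[
    \|lu/M\|^2=\cO\bigl(N^\delta L^2/(p|\mathcal C|)\bigr)=\cO(N^\delta L^3/V).
\]
This implies $\|lu/M\|\le1/(2K)$, a bound that is trivial when $K=1$. By \eqref{eq:decay}, we may
therefore restrict the sum over $l$ in \eqref{eq:poisson} to
\[
    \mathcal B=\{l\in\Z:|l|\le LM,\ \|lu/M\|\le1/(2K)\}.
\]

The kernel $\sum_{|k|<K}(1-|k|/K)\ee(kx)$ is nonnegative, and it is $\Omega(K)$ when
$\|x\|\le1/(2K)$. Evaluate it at $x=lu/M$, multiply by $g(l/(LM))$, and sum over $l$. Poisson summation
gives
\[
    |\mathcal B|\le\cO\Bigl(\frac{LM}{K}\Bigr)\sum_{|k|<K}\sum_{j\in\Z}g\bigl(L(ku-jM)\bigr)
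    =\cO\Bigl(\frac{LM}{K}\Bigr)\bigl(1+\nu(M)\bigr).
\]
Here we used that the inner sum is always $\cO(1)$, and is negligible unless $M$ divides $\rnd{|k|u}$.

It remains to cover $\mathcal B$ by a progression. Consider the planar lattice of points
$\bigl(l/(LM),\,2K(lu/M-j)\bigr)$ with $l,j\in\Z$. Its points in $[-1,1]^2$ map onto $\mathcal B$, at
most two to one. Compute a Gauss-reduced basis $b_1,b_2$, whose angle lies between $60^\circ$ and
$120^\circ$. Every point $l_1b_1+l_2b_2$ in the square has $|l_i|\le2/|b_i|$ for $i=1,2$. Conversely,
every point with $|l_i|\le1/(2|b_i|)$ for $i=1,2$ lies in the square. So the box
$\{|l_i|\le2/|b_i|\}$ has $\cO(|\mathcal B|)$ integer points and covers $\mathcal B$. We evaluate the
characteristic functions of $S$ and $Y$ on it by Lemma~\ref{lem:char} and Fact~\ref{fact:nufft}, and we
sum over the distinct $l\in\mathcal B$.
\end{proof}

The integers $\rnd{ku_i}$ are nonzero and bounded by $2^{\cO(B)}$. As in Fact~\ref{fact:good}, at least
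$7/8$ of the primes $q\in\mathcal P$ therefore satisfy $\nu(Mq)\le\tau\nu(M)$. In each of the $J$ steps
of Section~\ref{sec:period}, we choose a good prime that also has this property. After $j$ steps,
$\nu(M)\le K\tau^j$. Each candidate $Mq$ in the next step has $\nu(Mq)\le\nu(M)$, so \eqref{eq:period}
gives
\[
    \frac{Mq}{K}\bigl(1+\nu(Mq)\bigr)\le\frac{\Delta}{\gamma'K}+2P(2P\tau)^j
    =\tcO\bigl(N^{\cO(\delta)}/\gamma\bigr).
\]
All periods are at most $N^{2.5+\cO(\delta)}$, so Claim~\ref{claim:evaluate} applies. There are
$\polylog$ scales, steps and candidates. For the final period, $F_\psi(M)$ is within $\gamma'$ of
$\E\psi(U/r)$.
\end{proof}

\section{Exceptional Items}
\label{sec:exceptional}
For a finitely supported function $f$, write $f^\le(t)=\sum_{x\le t}f(x)$. For a set $E$ of items and an
integer $k\ge1$, let $f_{E,k}(t)$ be the number of subsets of $E$ that have weight $t$ and at most $k$
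items.

\begin{lemma}[Exceptional Lemma]
\label{lem:exceptional}
Suppose that the weights in $E$ are positive $B$-bit integers, where $B\ge L$, and that
$k\le\polylog$. We can compute a nondecreasing right-continuous step function $h$ with $\tcO(1/\eps)$
steps such that $|h-f_{E,k}^\le|\le\eps f_{E,k}^\le$ everywhere. The running time is
\[
    \tcO\Bigl(n+\eps^{-1}\min\bigl\{n,\ \eps^{-1},\ N^{\cO(\delta)}B^{\cO(1)}\bigr\}\Bigr).
\]
\end{lemma}

\subsection{Approximate Convolution}
A \emph{table} is a finitely supported nonnegative function on $\Z$ whose total is at most
$2^{\polylog}$ times its first nonzero value. Following~\cite{GMW18,JPS26}, we call $\widetilde f$ a
\emph{$(1\pm\gamma)$-sum-approximation} of $f$ if $|\widetilde f^\le-f^\le|\le\gamma f^\le$ everywhere.
Every table has one with $\tcO(1/\gamma)$ atoms~\cite{GMW18}. To find it, scan the atoms in order and
keep a position whenever the prefix sum has grown by a factor $1+\gamma$ since the last kept position.
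We call this \emph{sparsification}.

\begin{lemma}
\label{lem:convolution}
Let $\eps/\polylog\le\gamma\le1/2$ and $B\ge L$. Let $f$ and $f'$ be tables with $\tcO(1/\gamma)$ atoms
at $B$-bit positions. A $(1\pm\gamma)$-sum-approximation of the convolution $f\star f'$ can be computed
in time $N^{\cO(\delta)}B^{\cO(1)}/\gamma$.
\end{lemma}
\begin{proof}
Brute force suffices if $B>\sqrt N$, so assume otherwise. We first treat the case where $f$ and $f'$ are
the distributions of independent random variables $Y$ and $Y'$, and we allow an additive error
$\cO(\gamma_1)$. Here $\gamma_1=\gamma/\polylog$ is the reciprocal of an integer.

\emph{A batch of thresholds.} Suppose we want $\Pr[Y+Y'<t]$ within $\gamma_1$ for each of at most
$1/\gamma_1$ half-integers $t$. Apply \eqref{eq:scales} to $U_t=Y+Y'-t$ and fix a scale. For a given
period $M$, Fact~\ref{fact:nufft} computes the characteristic functions of $Y$ and $Y'$. Its transpose
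then evaluates \eqref{eq:poisson} for all $t$ at once. The time is $\tcO(M+1/\gamma_1)$.

Start with $M=1$ and with all unanswered thresholds active. Each active threshold has its own set of good
primes, which contains at least $3/4$ of $\mathcal P$. So some prime is good for at least half of the
active thresholds. Multiply $M$ by this prime and deactivate the other thresholds. After $J$ steps, with
$\gamma'=\Theta(\gamma_1/B)$, the thresholds that are still active are answered at this scale. By
\eqref{eq:period}, they form at least a fraction $2^{-J}\ge1/\Delta$ of those we started with. Hence
$\cO(\Delta L)$ repetitions answer all thresholds, and the batch takes time $\Delta/\gamma$ over all
scales.

\emph{Additive approximation.} Run $1/\gamma_1$ binary searches in parallel, using $\cO(B)$ batches. The
$j$th search finds an integer $t_j$ between the smallest and the largest value of $Y+Y'$ such that
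\[
    \Pr[Y+Y'<t_j]\le(j+1)\gamma_1\qquad\text{and}\qquad\Pr[Y+Y'\le t_j]\ge(j-1)\gamma_1.
\]
Place an atom of size $\gamma_1$ at each $t_j$. The resulting distribution function has error
$\cO(\gamma_1)$ everywhere. It has no error to the left of the support of $Y+Y'$.

\emph{Relative approximation.} For general tables, scale $f$ so that its first atom has size $1$. Cut it
from left to right into $\polylog$ pieces $f_0,f_1,\dots$ with totals $1,1,2,4,\dots$. Atoms may be
split, and the last piece may be smaller. Do the same for $f'$. Apply the additive approximation to every
pair $(f_a,f'_b)$ after normalizing it, and add the rescaled results.

Write $|f_a|$ for the total of $f_a$. The piece $f_{\max\{a-1,0\}}$ has total at least $|f_a|/2$ and lies
at or before the first position of $f_a$. The same holds for $f'$. So if the pair $(f_a,f_b')$ has any
error at $t$, then $(f\star f')^\le(t)\ge|f_a||f_b'|/4$. Each pair thus causes relative error
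$\cO(\gamma_1)$. We choose $\gamma_1$ so that these errors add up to at most $\gamma$.
\end{proof}

\subsection{Exceptional Lemma}
The generating function below, and the bound on its cancellation, appear in~\cite[Section~2]{CMMZ26}. We
evaluate it by deterministic convolutions.

\begin{proof}[Proof of Lemma~\ref{lem:exceptional}]
Let $E_0$ consist of the $\min\{|E|,3k^2\}$ lightest items of $E$. Identify tables with polynomials in
$x$, and put $P_j=\sum_{i\in E\setminus E_0}x^{jw_i}$. With a formal variable $s$ satisfying $s^2=1$,
consider
\[
    \prod_{i\in E_0}(1+zx^{w_i})\cdot\exp\Bigl(\sum_{j\ge1}s^{j-1}z^jP_j/j\Bigr).
\]
Write the sum of the coefficients of $z^0,\dots,z^k$ as $f_++sf_-$. Both $f_+$ and $f_-$ are
nonnegative. At $s=-1$, the exponential equals $\prod_{i\in E\setminus E_0}(1+zx^{w_i})$, so
$f_+-f_-=f_{E,k}$. At $s=1$, it equals $\prod_{i\in E\setminus E_0}(1-zx^{w_i})^{-1}$. So $f_++f_-$
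counts the multisets of size at most $k$ in which only items outside $E_0$ may repeat.

Fix $t$. Let $V_m$ be the number of these multisets that have weight at most $t$ and exactly $m$ surplus
copies. If $m\ge1$, we can replace one surplus copy by an unused item of $E_0$ in at least $2k^2$ ways,
without increasing the weight. Each resulting multiset arises in at most $k^2$ ways. Hence
$V_m\le V_{m-1}/2$, and
\begin{equation}
\label{eq:cancel}
    f_+^\le+f_-^\le\le2f_{E,k}^\le.
\end{equation}

The coefficient $Q_j$ of $z^j$ in the exponential satisfies $Q_0=1$ and
$jQ_j=\sum_{i=1}^js^{i-1}P_iQ_{j-i}$. Thus $f_+$ and $f_-$ are obtained by $\poly(k)$ additions, positive
scalings, shifts and convolutions. One factor of every convolution is some $P_i$. Every nonzero entry of
an exact intermediate result is at least $1/k!$, and every total is at most $2^{\polylog}$, so these
results are tables.

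Sparsify the $P_i$ and every intermediate result, with $\gamma=\eps/\poly(k)$. The operations preserve
sum-approximations, and the accumulated relative error is $\gamma\poly(k)\le\eps/2$. Each sparsified
$P_i$ has $\min\{n,\tcO(1/\eps)\}$ atoms. We obtain the claimed time by performing the convolutions
either by brute force or by Lemma~\ref{lem:convolution}. By \eqref{eq:cancel}, the difference of the two
computed prefix sums approximates $f_{E,k}^\le$ within a factor $1\pm\eps$. Let $h$ be its running
maximum. Since $f_{E,k}^\le$ is nondecreasing, $h$ has the same guarantee.
\end{proof}

\section{FPTAS for \#Knapsack}
\label{sec:fptas}

\subsection{Exponential Tilting}
For $\lambda\ge0$, put $p_i=1/(1+e^{\lambda w_i})$ and
$\Psi(\lambda)=e^{\lambda T}\prod_i(1+e^{-\lambda w_i})$. Then
\begin{equation}
\label{eq:tilt}
    \Pr[X=x]=e^{\lambda(T-w\cdot x)}/\Psi(\lambda).
\end{equation}
In particular, an event of probability $\pi$ contains at most $\pi\Psi(\lambda)$ feasible subsets. The
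existence of a tilt with $\Psi(\lambda)=\cO(nZ)$ is shown in~\cite[Section~2]{CMMZ26}. To find one
deterministically, we minimize $\Psi$.

\begin{lemma}
\label{lem:tilt}
In $\tcO(n)$ time we can find a rational $\lambda>0$ with $\Psi(\lambda)=\cO(nZ)$.
\end{lemma}
\begin{proof}
If $Z\ge2^{n-1}$, then $\Psi(0)\le2Z$. Otherwise some $\lambda$ gives $\Pr[S\le T]=1/2$. Take independent
copies $X$ and $X'$, and change $X$ into $X'$ one coordinate at a time. With probability at least $1/4$,
some step $i$ turns a feasible set $I$ into the infeasible set $I\cup\{i\}$. The set after step $i$ has
the law of $X$, and every infeasible set has probability at most $1/\Psi(\lambda)$. Hence
$1/4\le nZ/\Psi(\lambda)$. In both cases, $\min\Psi\le4nZ$.

As a function of $\lambda T$, the quantity $\ln\Psi$ is convex and $n$-Lipschitz. It attains its minimum
in $[0,n]$, because $\Psi(0)=2^n$ and $\Psi(\lambda)\ge e^{\lambda T}$. A binary search on the sign of
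the derivative, over the positive multiples of $1/n$, finds the minimum within $\cO(1)$.
\end{proof}

\subsection{The Algorithm}
The last ingredient counts the core. It is stated for weights scaled so that $\lambda=1$, and it is proved
in Section~\ref{sec:core}.

\begin{lemma}[Core Lemma]
\label{lem:core}
Let $G_0$ be a set of items with $\polylog$-structured weights in $(0,4L]$, and let
$p_i=1/(1+e^{w_i})$. In $\tcO(n)$ time we can find $G\subseteq G_0$ with $p(G_0\setminus G)\le\polylog$
and the following property.

Suppose we are given $T$, a number $R\le\polylog$, and a nondecreasing right-continuous step function
$h\ge0$ with $\tcO(1/\eps)$ steps. For $\mathcal F\subseteq\{0,1\}^G$, write
$Z(\mathcal F)=\sum_{x\in\mathcal F}h(T-w\cdot x)$. In time $\tcO(n+N^{\cO(\delta)}/\eps)$ we can compute
$Z(\mathcal R)$ within $\cO(\eps)Z(\{0,1\}^G)$, for some family $\mathcal R$. For random
$X\in\{0,1\}^G$, the probability that $X\notin\mathcal R$ and $T-R\le w\cdot X\le T$ is negligible.
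\end{lemma}

The algorithm has five steps.
\begin{enumerate}
    \item Find $\lambda$ by Lemma~\ref{lem:tilt}. Delete all items with $\lambda w_i>3L$.
    \item Apply Lemma~\ref{lem:structure}. Let $G_0$ be the set of items outside $E$, replace their
    weights by $w_i'$, and recompute $p_i=1/(1+e^{\lambda w_i})$.
    \item Apply the first part of Lemma~\ref{lem:core} to the weights $\lambda w_i$, and add
    $G_0\setminus G$ to $E$.
    \item Put $k=\lceil2p(E)\rceil+L^2$. Compute an approximation $h$ of $f_{E,k}^\le$ by
    Lemma~\ref{lem:exceptional}, after clearing the common denominator of the weights.
    \item Rescale the weights, the capacity and the positions of the steps of $h$ by $\lambda$. Output
    the estimate of Lemma~\ref{lem:core} with $R=4Lk+L^2$.
\end{enumerate}

\paragraph{Correctness.}
After Step 1, we have $p_i\ge N^{-\cO(1)}$ and $0\le\lambda S\le3Ln$. So $\lambda S$ lies in some
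half-open interval of length $1$ with probability greater than $2N^{-3}$. This forces $\lambda\eta<1$ in
Step 2, and the new weights satisfy $\lambda w_i\le4L$, as Step 3 requires.

Deleting items and increasing weights can only decrease $\Psi(\lambda)$, the probabilities $p_i$, and the
family of feasible subsets. By \eqref{eq:tilt}, at every stage an event of probability $\pi$ contains
$\cO(\pi nZ)$ feasible subsets. Each of the following families therefore has size $\cO(\eps Z)$.
\begin{itemize}
    \item The feasible subsets that contain a deleted item. Their probability is at most $ne^{-3L}$.
    \item The subsets made infeasible by the rounding. They had weight in $(T-\eta,T]$, so their
    probability was at most $2N^{-3}$.
    \item The feasible subsets with more than $k$ items of $E$. By Chernoff's bound, their probability is
    at most $e^{2p(E)-k}\le e^{-L^2}$.
    \item The subsets of weight less than $T-L^2/\lambda$. By \eqref{eq:tilt}, there are at most
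    $e^{-L^2}\Psi(\lambda)$ of them.
\end{itemize}
In every other feasible subset, the part in $G$ has weight in $[T-R/\lambda,T]$. By
Lemma~\ref{lem:core}, all but $\cO(\eps Z)$ of these subsets have that part in $\mathcal R$. Since $h$ has
relative error $\eps$, we conclude that
\[
    (1-\cO(\eps))Z\le Z(\mathcal R)\le Z(\{0,1\}^G)\le(1+\eps)Z.
\]
Hence the output is $(1\pm\cO(\eps))Z$.

\paragraph{Time Complexity.}
Steps 1 to 3 take $\tcO(n)$ time. In Step 4 we have $k\le\polylog$ and $B=\cO(\log T+L)$. The total time
is
\[
    \tcO\Bigl(n+N^{\cO(\delta)}\eps^{-1}
    +\eps^{-1}\min\bigl\{n,\ \eps^{-1},\ N^{\cO(\delta)}\log^{\cO(1)}(2T)\bigr\}\Bigr).
\]
For $x\ge1/\eps$ and a constant $0<\mu<1$, the weighted AM--GM inequality gives
\[
    N^\mu x=\cO(n^\mu x^{1+\mu})=\cO\bigl(n+x^{(1+\mu)/(1-\mu)}\bigr).
\]
Apply this with $\mu=\cO(\delta)$, taking $x=1/\eps$ or $x=\log^{\cO(1)}(2T)/\eps$, and rescale $\delta$.
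If $\log T\le(n/\eps)^c$ for a small enough $c$, the power of $\log(2T)$ is itself $N^{\cO(\delta)}$.
This proves Theorems~\ref{thm:main} and~\ref{thm:logT}.

\subsection{Core Lemma}
\label{sec:core}
A direct application of the Threshold Lemma is not accurate enough. If the weights are close to multiples
of one number, the law of $S$ consists of narrow peaks, and most feasible subsets may lie in the tail of
one peak. We therefore separate the index of a peak from the position inside it. We then cut the range
into $\polylog$ cells and tilt again in each cell.

Consider a decomposition $w_i=\omega a_i+b_i$ on $G$, with integers $0\le a_i\le8L$. Put
\[
    \sigma_a^2=\sum_iv_ia_i^2,\qquad\sigma_b^2=\sum_iv_ib_i^2,\qquad
    \ell=\min\{1,\sigma_b/L^4\},\qquad y_i=(a_i/\sigma_a,\ b_i/\sigma_b).
\]
If the vector $a$ or $b$ is zero, we omit the corresponding coordinate throughout, together with its
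frequency variable and its factor $1/\sigma_a$ or $\ell/\sigma_b$. The lemma is trivial if $G$ is empty.

\begin{definition}[Regular decomposition]
The decomposition is \emph{regular} if the following conditions hold.
\begin{itemize}
    \item[(R1)] $|y_i|=\cO(L^{-3})$ for all $i$, and the eigenvalues of
    $\Sigma=\sum_iv_iy_iy_i^{\top}$ are $\Theta(1)$.
    \item[(R2)] Whenever $|\xi|\le1/2$ and $|\theta|\le2/\ell$, either $|\xi a_i+\theta b_i|\le1/2$ for
    all $i$, or $\sum_ip_i\|\xi a_i+\theta b_i\|^2\ge L^2$.
    \item[(R3)] If $a\ne0$, then $\omega\ge1/4$ and $\sigma_b\le L^4$.
\end{itemize}
\end{definition}

\begin{lemma}
\label{lem:regular}
In $\tcO(n)$ time we can find $G\subseteq G_0$ with $p(G_0\setminus G)\le\polylog$ and a regular
decomposition on $G$.
\end{lemma}
\begin{proof}
For each multiple $\theta'$ of $1/(16L)$ in $[0,2]$, form the \emph{candidate} $a_i=\rnd{\theta'w_i}$ and
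compute
\[
    s^2=\min_\omega\sum_iv_i(w_i-\omega a_i)^2.
\]

\emph{Case 1: every candidate has $s>L^4$.} Take $G=G_0$, $a=0$ and $b=w$. The candidate $\theta'=0$
shows that $\sigma_b>L^4$. This gives (R1) and $\ell=1$. The first alternative of (R2) holds for
$|\theta|\le1/(8L)$. For $1/(8L)<\theta\le2$, let $a'$ be the candidate of the nearest $\theta'$. Then
$|\theta w_i-a_i'|\le5/8$, which implies $|\theta w_i-a_i'|\le2\|\theta w_i\|$. Hence
$4D(\theta)\ge\theta^2L^8\ge4L^2$. Negative $\theta$ are symmetric.

\emph{Case 2: some candidate $a$ has $s\le L^4$.} Start with $G=G_0$ and repeat the following round.
\begin{enumerate}
    \item Compute $s$ and a minimizer $\omega$ on the current set $G$, and put $b_i=w_i-\omega a_i$.
    \item Remove the items with $|b_i|>s/L^6$.
    \item For each $j\ge1$, remove all items with $a_i=j$ if their mass is less than $L^8$.
    \item Let $s'$ be the value of $s$ on the remaining set. Stop if $s'\ge s/2$.
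\end{enumerate}
Since $v_i\ge p_i/2$, a round removes mass $\cO(L^{12})$.

We claim that there are $\polylog$ rounds. If $a\ne0$ on $G$, Lagrange's identity gives
$s^2\sigma_a^2=\sum_{i<j}v_iv_j(a_iw_j-a_jw_i)^2$. Otherwise $s^2=\sum_iv_iw_i^2$. In both cases, a
nonzero $s$ is within a factor $N^{\cO(1)}$ of $|z\cdot w|$ for some integer vector $z$ with
$\|z\|_1\le16L$. So every $\cO(L)$ rounds, a number of this form drops by a factor greater than two.
Lemma~\ref{lem:compress} preserves each inequality $|z\cdot w|>2|z'\cdot w|>0$. The compressed numbers are
integers of $\polylog$ bits, which proves the claim.

In the last round, $s/2\le s'\le\sigma_b\le s$, so $|b_i|\le2\sigma_b/L^6$. Every nonzero value of $a$ is
carried by mass at least $L^8$, so $a_i/\sigma_a=\cO(L^{-4})$. The matrix $\Sigma$ has unit diagonal. If
it has two rows, its determinant is $(s'/\sigma_b)^2\ge1/4$. This proves (R1). If $a\ne0$, then $\omega$
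is a weighted average of ratios $w_i/a_i$ with $a_i\ge1$. Each such ratio is at least $1/4$, which proves
(R3). Finally, if $a\ne0$, divide $a$ by the gcd of its entries and multiply $\omega$ by it. This
preserves (R1) and (R3).

For (R2), note that $|\theta b_i|\le4/L^2\le1/(32L)$. This settles the case $a=0$, so let $a\ne0$. If
$\|\xi a_i\|\ge1/(16L)$ for some $i$, then the items with this value of $a_i$ contribute at least
$L^8/(32L)^2\ge L^2$. Otherwise put $n_i=\rnd{\xi a_i}$. Then $|n_ia_j-n_ja_i|<1$ for all $i,j$, so
$(n_i)_i$ is a multiple of $a$. The multiplier is an integer because $a$ has gcd one. It lies within
$1/(16L)$ of $\xi$, so it is zero. Hence $|\xi a_i|<1/(16L)$ for all $i$, and the first alternative holds.
\end{proof}

Fix a regular decomposition. For $m\in\Z$ and $t\in\ell\Z$, define a \emph{cell} and its \emph{left
neighbor} by
\[
    \mathcal C=\{x:a\cdot x=m,\ t<b\cdot x\le t+\ell\},\qquad
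    \mathcal C^-=\{x:a\cdot x=m,\ t-\ell<b\cdot x\le t\}.
\]
If $a=0$, we take only $m=0$. If $b=0$, we take only $t=0$ and put
$\mathcal C=\mathcal C^-=\{x:a\cdot x=m\}$. The \emph{position} of the cell is
\[
    z=\Bigl(\frac{m-\E[a\cdot X]}{\sigma_a},\ \frac{t-\E[b\cdot X]}{\sigma_b}\Bigr).
\]
Put $\zeta=\Sigma^{-1}z$. Let $\Pr'$ be the product distribution obtained by multiplying the odds
$p_i/(1-p_i)$ by $e^{\zeta\cdot y_i}$, and let $\E'$ be its expectation.

\begin{lemma}[Local lower bound]
\label{lem:local}
If $|z|\le2L$, then the new probabilities satisfy $p_i'=(1+o(1))p_i$, and
$\Pr'[\mathcal C^-]=\Omega\bigl(\ell/(\sigma_a\sigma_b)\bigr)$.
\end{lemma}
\begin{proof}
By (R1), $|\zeta|=\cO(L)$ and $|\zeta\cdot y_i|=\cO(L^{-2})$. Therefore
$p_i'=p_i+v_i\,\zeta\cdot y_i+\cO(v_i(\zeta\cdot y_i)^2)$. Under $\Pr'$, the vector
$Y=\sum_iy_i(X_i-p_i)-z$ has mean $\cO(L^{-3}\zeta^\top\Sigma\zeta)=o(1)$ and covariance $\Sigma+o(1)$. Its
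independent summands are uniformly $o(1)$. By Taylor expansion, its characteristic function satisfies
\[
    \chi(u)\coloneqq\E'\ee(u\cdot Y)=\exp(-2\pi^2u^\top\Sigma u)+o(1)
\]
uniformly on bounded sets.

Let $f(x)=-4x(x+1)\bigl(\sin(2x+1)/(2x+1)\bigr)^4$. Then $f\le\one_{(-1,0]}$, the transform $\widehat f$
is continuous and supported in $[-2,2]$, and $\widehat f(0)=\pi/12>0$. Fourier inversion and the
substitution $u=(u_a,u_b)=(\sigma_a\xi,\sigma_b\theta)$ give
\[
    \Pr'[\mathcal C^-]\ge\E'\Bigl[\one_{a\cdot X=m}\,f\Bigl(\frac{b\cdot X-t}{\ell}\Bigr)\Bigr]
    =\frac{\ell}{\sigma_a\sigma_b}\int\widehat f(\ell u_b/\sigma_b)\,\chi(u)\,du.
\]
If $b=0$, the factors $f$ and $\widehat f$ are omitted. The integral is over the box
$|u_a|\le\sigma_a/2$, $|u_b|\le2\sigma_b/\ell$. This box has volume $N^{\cO(1)}$, and its sides are
$\Omega(L^3)$. On it, (R1), (R2) and \eqref{eq:decay} give
$|\chi(u)|\le e^{-\Omega(|u|^2)}+e^{-\Omega(L^2)}$. Since $\ell/\sigma_b=o(1)$, the integral equals
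$\widehat f(0)\int\exp(-2\pi^2u^\top\Sigma u)\,du+o(1)$, which is $\Omega(1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:core}]
Take $G$ from Lemma~\ref{lem:regular}. Call a cell \emph{relevant} if $|z|\le2L$ and
$T-R-1\le\omega m+t\le T$. Let $\mathcal R$ be the union of the relevant cells. By (R1) and Bernstein's
inequality, the cells with $|z|>2L$ have total probability $e^{-\Omega(L^2)}$. So $\mathcal R$ has the
required property.

There are $\polylog$ relevant cells. If $\sigma_b\le L^4$, there are $\cO(L^5)$ choices of $t$, and by
(R3) each allows $\cO(R+1)$ choices of $m$. Otherwise $a=0$ and $\ell=1$, and there are $\cO(R+1)$
choices of $t$.

Fix a relevant cell $\mathcal C$ and put $h_0=h(T-\omega m-t)$. The probability $\Pr'[X=x]$ is
proportional to $\exp(-w\cdot x+\sum_ix_i\,\zeta\cdot y_i)$. So for $a\cdot x=m$,
\[
    1/\Pr'[X=x]=\Xi\,e^{\kappa(b\cdot x-t)},\qquad\kappa=1-\zeta_b/\sigma_b,
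\]
where $\Xi$ can be computed in $\tcO(n)$ time and $|\kappa|\ell\le2$. If $b=0$, the exponential factor is
absent. Since $h$ is nondecreasing, we obtain
\begin{equation}
\label{eq:neighbor}
    Z(\mathcal C^-)=\Omega\bigl(\Xi\,h_0\Pr'[\mathcal C^-]\bigr).
\end{equation}
We also have $Z(\mathcal C)=\Xi\,\E'[\one_{a\cdot X=m}F(b\cdot X)]$, where
\[
    F(u)=e^{\kappa(u-t)}\,h(T-\omega m-u)\,\one_{(t,t+\ell]}(u).
\]
If $b=0$, use $F=h_0\one_{(-1,0]}$ instead. Replace the exponential by a left-continuous step function with
$\cO(1/\eps)$ steps. This changes $Z(\mathcal C)$ by a factor $1\pm\cO(\eps)$. Now
$F(u)=\sum_j\alpha_j\one_{u\le t_j}$, with $\tcO(1/\eps)$ terms and $\sum_j|\alpha_j|=\cO(h_0)$.

To enforce $a\cdot X=m$, use the weights $w_i^*=w_i+N^2a_i$. They are still $\polylog$-structured. If
$a\ne0$, then (R1) and (R3) give $|b\cdot x|+|t|+1<N^2$ for every $x$. Hence, in all cases,
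\[
    \one_{a\cdot x=m}F(b\cdot x)=F\bigl(w^*\cdot x-(\omega+N^2)m\bigr).
\]
Apply Lemma~\ref{lem:threshold} to $w^*$ and $\Pr'$ with $\gamma=\eps/L^5$, once for the positive
coefficients $\alpha_j$ and once for the negative ones. This computes the expectation within
\[
    \cO\bigl(h_0\gamma/(1+\sigma^*/W^*)\bigr),
\]
where $\sigma^*$ is the standard deviation of $w^*\cdot X$ under $\Pr'$ and $W^*=\max_iw_i^*$. We compare
this error with Lemma~\ref{lem:local}.
\begin{itemize}
    \item If $a\ne0$, then $\sigma^*/W^*=\Omega(\sigma_a/L)$ and
    $\Pr'[\mathcal C^-]=\Omega(1/(L^4\sigma_a))$.
    \item If $a=0$ and $\sigma_b>L^4$, then $\sigma^*/W^*=\Omega(\sigma_b/L)$ and
    $\Pr'[\mathcal C^-]=\Omega(1/\sigma_b)$.
    \item If $a=0$ and $\sigma_b\le L^4$, then $\Pr'[\mathcal C^-]=\Omega(L^{-4})$.
\end{itemize}
In each case the error is $\cO(\eps h_0\Pr'[\mathcal C^-])$. By \eqref{eq:neighbor}, we have computed
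$Z(\mathcal C)$ within $\cO(\eps)(Z(\mathcal C)+Z(\mathcal C^-))$. Distinct cells have disjoint left
neighbors, so the errors add up to $\cO(\eps)Z(\{0,1\}^G)$. Each of the $\polylog$ relevant cells takes
time $\tcO(n+N^{\cO(\delta)}/\eps)$.
\end{proof}

\end{document}
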